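\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\YY}{\mathbb{Y}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title{Plateau's laws for anisotropic minimal sets,\\ and spiralling tetrahedral points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Plateau's laws for two-dimensional sets in $\RR^3$ that almost minimize an anisotropic area close to the usual one. Such a set is made of $C^{1,\beta}$ sheets and triple curves, and of isolated points near which it is bi-Lipschitz equivalent to the tetrahedral cone. In contrast with J. E. Taylor's theorem, this equivalence cannot be made $C^1$: for an open set of integrands accumulating at the area, there are minimizers with a tetrahedral point at which no blow-up limit is a cone. The regularity of triple junctions is proved in every dimension.
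\end{abstract}

\section{Introduction}

In 1976, J. E. Taylor \cite{Ta} proved Plateau's laws. Her theorem says that a two-dimensional set in $\RR^3$ which almost minimizes area is locally $C^{1,\alpha}$ equivalent to one of three cones: a plane, a $\YY$ set (three half-planes meeting along a line at $120^\circ$), or a $\TT$ set (the cone over the edges of a regular tetrahedron).

Later work has followed two lines. The first starts from Reifenberg's disk theorem \cite{Re}. David, De Pauw and Toro \cite{DDT} showed that a set which is close to one of the three cones at all points and scales is a bi-H\"older image of such a cone. David \cite{D1,D2} used this to reprove Taylor's theorem and to extend much of it to higher codimension. Liang and Zhang \cite{LZ} have extended the parameterization to cones over simplicial complexes in $\RR^N$, with a view to the regularity of sets that have such cones as blow-up limits.

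The second line works with stationary varifolds. Simon \cite{S1} proved the regularity of triple junctions in all dimensions, and Colombo, Edelen and Spolaor \cite{CES} treated products of $\RR^k$ with two-dimensional polyhedral cones. Recently Caselli and Lihn \cite{CL} showed that the three cones are the only minimal sets in the whole of $\RR^3$.

These regularity theorems for minimal sets all concern the Euclidean area, and all use its monotonicity formula. Almgren's theory \cite{Al}, however, was designed for surface tensions that depend on the tangent plane, as they do for the grain boundaries of a crystal. For these there is no such formula \cite{All}. Almgren proved that minimizers are regular almost everywhere. Lawlor and Morgan \cite{LM} gave examples of minimizing cones, and networks in the plane are well understood \cite{FPS}. But to our knowledge no description of the singularities of anisotropic minimal sets of dimension at least two was available, even for surface tensions close to a constant.

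In this paper we find what becomes of Taylor's theorem under a small anisotropy. The topological part of the theorem survives, and so does the regularity of triple junctions. The existence of tangent cones does not.

We first fix some notation. An \emph{integrand} is a smooth, positive, even function $F$ on $\mathbb S^n$, extended to $\RR^{n+1}$ as a homogeneous function of degree one. We write $\|\cdot\|$ for the norm of $C^3(\mathbb S^n)$. For an $n$-rectifiable set $E$ with unit normal $\nu$, let $\FF(E)=\int_E F(\nu)\,d\HH^n$. Fix $\beta\in(0,1)$, and let $h(r)=\Lambda r^{2\beta}$ with $\Lambda\ge0$.

Let $E$ be a rectifiable, relatively closed subset of an open set $U$, such that $\HH^n|_E$ is locally finite and has support $E$. Following \cite{Al}, we call $E$ \emph{almost $F$-minimal in $U$} if
\[
\FF(E\cap A)\le (1+h(r))\,\FF(\varphi(E\cap A)),\qquad A=\{x:\varphi(x)\ne x\},
\]
for every Lipschitz map $\varphi$ such that $A\cup\varphi(A)$ lies in a closed ball of radius $r$ contained in $U$. At small scales this class includes the interfaces of minimizing bubble clusters \cite[Chapter VI]{Al}. We call $E$ \emph{$F$-minimal} if $\Lambda=0$, and \emph{minimal} if also $F=1$ on $\mathbb S^n$.

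A point of $E$ is \emph{regular} if $E$ is a $C^1$ hypersurface near it. It is a \emph{triple point} if, near it, $E$ consists of three $C^1$ hypersurfaces with a common boundary. At a triple point, let $\nu_i$ be the unit normals and $\tau_i$ the inner unit conormals of the three sheets. The rule of $120^\circ$ is then replaced by Herring's law \cite{He}, which reads
\begin{equation}\label{herring}
\sum_{i=1}^3 S_F(\nu_i)\tau_i=0,\qquad\text{where }\ S_F(\nu)w=F(\nu)w-(DF(\nu)\cdot w)\,\nu .
\end{equation}

\begin{theorem}\label{thmA}
For each $\delta>0$ there is $\eta=\eta(\beta,\delta)>0$ with the following property. Let $n=2$ and $\|F-1\|\le\eta$, and let $E$ be almost $F$-minimal in $U\subset\RR^3$. Then each $x\in E$ is of one of three types.
\begin{enumerate}
\item $E$ is a $C^{1,\beta}$ surface near $x$.
\item Near $x$, $E$ consists of three $C^{1,\beta}$ surfaces bounded by the same $C^{1,\beta}$ curve, along which \eqref{herring} holds.
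\item All other points of $E$ near $x$ are of the first two types. There are a $\TT$ set $T$ centered at $0$ and a $(1+\delta)$-bi-Lipschitz map $\Phi$ of $\RR^3$ onto itself, such that $\Phi(0)=x$ and $E$ coincides with $\Phi(T)$ near $x$.
\end{enumerate}
\end{theorem}

We call the points of the third type \emph{tetrahedral}. The next theorem shows that $\Phi$ cannot be taken differentiable at $0$.

\begin{theorem}\label{thmB}
There are an even polynomial $g$, a unit vector $e\in\RR^3$ and numbers $\eps_0,\zeta>0$ such that the following holds. Let $F=1+\eps G$ be an integrand on $\mathbb S^2$, with $0<\eps\le\eps_0$ and $\|G-g(\nu\cdot e)\|\le\zeta$. Then there is an $F$-minimal set $E$ in a ball of $\RR^3$, with a tetrahedral point $x$, such that no blow-up limit of $E$ at $x$ is a cone. Each of the four triple curves that end at $x$ winds infinitely many times around the line $x+\RR e$.
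\end{theorem}

In particular the blow-up limit at $x$ is not unique, and $E$ is not $C^1$ equivalent to any cone near $x$. Reifenberg-type theorems allow the approximating cone to turn forever as the scale decreases. Theorem \ref{thmB} shows that minimizers in $\RR^3$ really do this. The behavior is stable under perturbations of the integrand, and also of the set (Remark \ref{stable}).

The part of Theorem \ref{thmA} about triple junctions holds in all dimensions. In $\RR^{n+1}$, a $\YY$ set is a union of three half-hyperplanes meeting at $120^\circ$ along an $(n-1)$-plane, called its spine. For closed sets $E,Z$ and a ball $B$, let
\[
d(E,Z;B)=\max\Big\{\sup_{x\in E\cap B}\dist(x,Z),\ \sup_{x\in Z\cap B}\dist(x,E)\Big\}.
\]
Note that this distance is not normalized.

\begin{theorem}\label{thmC}
Let $n\ge2$, $\delta>0$ and $\gamma>n-2$. There is $\eta=\eta(n,\beta,\delta,\gamma)>0$ such that the following holds when $\|F-1\|\le\eta$.
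\begin{enumerate}
\item Let $E$ be almost $F$-minimal in $B(0,2)$ with $\Lambda\le\eta$. Suppose that $d(E,Y;B(0,2))\le\eta$ for a $\YY$ set $Y$ whose spine contains $0$. Then in $B(0,1/2)$, $E$ consists of three graphs over domains in the three hyperplanes of $Y$. Their common boundary is a graph over the spine, and \eqref{herring} holds along it. The four graphs have $C^{1,\beta}$ norm at most $\delta$.
\item For every almost $F$-minimal set, $\HH^\gamma$-almost every point is regular or triple.
\end{enumerate}
\end{theorem}

Our results are perturbative, and we make no claim about strongly anisotropic integrands. Theorems \ref{thmA} and \ref{thmB} use the classification of \cite{CL}. Theorem \ref{thmC} does not.

The proofs begin with compactness, which shows that $E$ is close to a cone at every point and scale. By \cite{DDT}, this already gives a bi-H\"older parameterization in $\RR^3$. To go further one has to linearize near the spine, and the difficulty is that the distance to the cone might concentrate there. Simon \cite{S1} excludes this with the monotonicity formula. We use instead a weighted supremum of the distances to cones over all smaller balls, which is finite for trivial reasons, and then remove it by absorption, in the spirit of \cite{S2}. The test fields that are constant across the spine, and the linear junction conditions, come from \cite{S1,CES}.

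At a tetrahedral point, the anisotropy exerts a force along each of the four edges. These forces have a total torque, which can be balanced only if the cone turns from one scale to the next. We show that the orientation $R\in SO(3)$ at scale $r$ follows, to first order in $\eps$, an explicit differential equation in $\log(1/r)$. Reductions of this kind are familiar for the area \cite{AS}, where they lead to gradient systems. Here the system need not be a gradient, and we choose $G$ so that it has an attracting periodic orbit.

The article is organized as follows. Section 2 collects the known results that we use and some facts about unions of three half-hyperplanes. Section 3 proves Theorem \ref{thmC}. In Section 4 we split $E$ into its three strata and prove Theorem \ref{thmA}. Section 5 derives the equation for the orientation, and Section 6 constructs the integrand and the set of Theorem \ref{thmB}.

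\section{Notations and geometric facts}

\subsection{Basic notations and known results}

Constants $c,C$ depend only on $n$ and $\beta$, unless we say otherwise. We denote by $\Sigma=\Sigma(E)$ the closed set of points of $E$ that are not regular, and we set
\[
b(r)=r\sqrt{h(r)}=\Lambda^{1/2}r^{1+\beta}.
\]
We always assume that $\|F-1\|$ is small, so that $F$ is uniformly elliptic, and we work at scales where $h$ is small. An almost $F$-minimal set is then quasiminimal for $\HH^n$, with a constant close to $1$. Hence the following applies.

\begin{theorem}[{\cite[Sections 2--4]{D1}, \cite{D3}}]\label{compact}
Almost $F$-minimal sets are locally Ahlfors regular, with uniform constants. Let $E_j$ be almost $F_j$-minimal in open sets that increase to $U$, with $\|F_j-1\|\to0$ and $\Lambda_j\to0$. Then a subsequence converges, in local Hausdorff distance, to a minimal set $E$ in $U$, and $\HH^n|_{E_j}\rightharpoonup\HH^n|_E$.
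\end{theorem}

\begin{theorem}[\cite{Al,DS}]\label{flat}
There is $\eta_1>0$ with the following property. Let $\|F-1\|\le\eta_1$, let $E$ be almost $F$-minimal in $B(x,r)$, and let $P$ be a hyperplane through $x$ such that $\kappa:=d(E,P;B(x,r))+b(r)\le\eta_1r$. Then $E$ coincides in $B(x,r/2)$ with the graph of a function $u$ over $P$, and $|\nabla u|+r^\beta[\nabla u]_{C^\beta}\le C\kappa/r$.
\end{theorem}

The graph property is the regularity theorem of \cite[Chapter IV]{Al}; its hypothesis on the mass follows from Theorem \ref{compact}. The linear bound is the usual Campanato estimate for almost minimizers; see \cite{DS}. As a consequence, the convergence in Theorem \ref{compact} is $C^1$ near the regular points of $E$, and limits of points of $\Sigma(E_j)$ lie in $\Sigma(E)$.

\begin{theorem}[\cite{S1}, see also \cite{CES}]\label{simon}
There are $\delta_1,\alpha>0$ with the following property. Let $E$ be minimal in $B(0,1)$ with $0\in\Sigma(E)$. Suppose that $d(E,Y;B(0,1))\le\delta\le\delta_1$ for a $\YY$ set $Y$ whose spine contains $0$. Then $0$ is a triple point, and its tangent $\YY$ set $Y'$ satisfies $d(E,Y';B(0,s))\le C\delta s^{1+\alpha}$ for $s\le1/2$.
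\end{theorem}

\begin{theorem}[\cite{CL}]\label{entire}
A nonempty two-dimensional minimal set in $\RR^3$ is a plane, a $\YY$ set or a $\TT$ set.
\end{theorem}

The first variation of $\FF$ along a vector field $X$ is
\[
\delta_FE(X)=\int_E S_F(\nu):\nabla X\,d\HH^n=\int_E\big(F(\nu)\operatorname{div}X-\nu\cdot\partial_{DF(\nu)}X\big)\,d\HH^n .
\]
Let $X$ be supported in $B(x,r)$, with $B(x,2r)\subset U$ and $|\nabla X|\le1$. Compare $E$ with its images under $\mathrm{id}+tX$, and optimize in $t$. This gives
\begin{equation}\label{firstvar}
|\delta_FE(X)|\le Cr^{n-1}b(r).
\end{equation}

\subsection{Books and their spines}

\begin{definition}[book]
A \emph{book} is a set $W=\bigcup_{i=1}^3(L+\RR_+\tau_i)$, where the \emph{spine} $L$ is an $(n-1)$-plane, and the $\tau_i$ are unit vectors orthogonal to $L$ whose mutual angles are within $1/100$ of $2\pi/3$. The three half-hyperplanes are its \emph{pages}. We let $\nu_i=J\tau_i$, where $J$ is a rotation by $\pi/2$ in $L^\perp$. The \emph{force} of $W$ is
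\[
f_F(W)=\sum_iS_F(\nu_i)\tau_i\in L^\perp,
\]
and $W$ is \emph{balanced} if $f_F(W)=0$.
\end{definition}

For the area, $f(W)=\sum\tau_i$, and the derivative of this sum with respect to the angles of two of the pages is invertible. By the inverse function theorem, we get the following.
\begin{equation}\label{balance}
\parbox{0.85\textwidth}{A book with small force can be balanced by turning two of its pages about the spine, through angles at most $C|f_F(W)|$.}
\end{equation}
In particular this applies to $\YY$ sets, whose force is at most $C\|F-1\|$.

We write $|W-W'|$ for the largest difference between the directions of the spines and of corresponding pages of two books. The following is elementary: if the spines meet $B(x,r/2)$ and $d(W,W';B(x,r))\le\kappa\le cr$, then $|W-W'|\le C\kappa/r$.

\begin{lemma}\label{spine}
There is $M>0$ such that the following holds. Let $E$ be almost $F$-minimal in $B(x,r)$, let $W$ be a book with spine $L$, and let $\kappa\ge d(E,W;B(x,r))+b(r)$. Then, in $B(x,r-3M\kappa)$:
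\begin{enumerate}
\item at distance at least $M\kappa/2$ from $L$, $E$ consists of three graphs with small slope over the pages, and so $\Sigma$ lies within $M\kappa$ of $L$;
\item every two-dimensional disk of radius $M\kappa$, centered on $L$ and orthogonal to $L$, meets $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement follows from Theorem \ref{flat} when $M$ is large. Suppose that a disk as in the second statement misses $\Sigma$. Then $E$ is a closed embedded $C^1$ hypersurface in a convex neighborhood of the disk. The boundary circle crosses $E$ transversally in exactly three points. This is impossible, because a contractible loop has even intersection number with such a hypersurface.
\end{proof}

\section{Regularity of triple junctions}

In this section we prove Theorem \ref{thmC}. Let $E$ be almost $F$-minimal. For $y\in\Sigma$, set
\begin{align*}
D(y,s)&=\inf\{d(E,W;B(y,s)):W\text{ is a balanced book whose spine contains }y\},\\
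N(y,r)&=\sup\{(r/s)^{1/2}D(z,s):z\in\Sigma\cap B(y,r),\ 0<s\le r\}.
\end{align*}
We first show that $D(y,s)/s$ stays small at all scales. We then linearize under a bound on $N$, and finally show that $D$ controls $N$.

\subsection{Closeness to books at all scales}

\begin{lemma}\label{allscales}
Let $\delta>0$. Suppose that $E$ is as in Theorem \ref{thmC}(1), with $\eta$ small enough. Then $D(y,s)\le\delta s$ for all $y\in\Sigma\cap B(0,3/2)$ and $s\le1/4$.
\end{lemma}

\begin{proof}
We claim that there is a constant $\theta\in(0,1)$ such that, for each small $\delta'$, the following holds when $\eta$ is small. If $y\in\Sigma$ and $E$ is $\delta'r$-close in $B(y,r)$ to a $\YY$ set with spine through $y$, then $E$ is $\delta'\theta r$-close in $B(y,\theta r)$ to another such set.

Otherwise, rescale a sequence of counterexamples with $\eta\to0$ so that $y=0$ and $r=1$. By Theorem \ref{compact} we get a minimal limit that is singular at $0$. By Theorem \ref{simon}, this limit is $C\delta'\theta^{1+\alpha}$-close to a $\YY$ set in $B(0,2\theta)$. This is a contradiction if $C\theta^\alpha\le1/2$.

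By Lemma \ref{spine}, $y$ is within $C\eta^{1/2}$ of the spine of $Y$, so the claim can be applied with $r=1/4$ and then iterated. Thus $E$ is $\theta^{-1}\delta's$-close to a $\YY$ set in $B(y,s)$ for every $s\le 1/4$. We conclude by \eqref{balance}.
\end{proof}

\subsection{The linearized problem}

Write points of $\RR^{n+1}$ as $(x,t)\in\RR^2\times\RR^{n-1}$, and let $L=\{x=0\}$. On a page of a book with spine $L$ we use the coordinates $(s,t)\mapsto(s\tau_i,t)$. For a Killing field $\xi$, we denote its flow by $e^{\kappa\xi}$.

\begin{lemma}\label{linear}
Let $E_j$ be almost $F_j$-minimal in $B(0,2)$, with $\|F_j-1\|\to0$. Let $\kappa_j\to0$, with $b_j(1)=o(\kappa_j)$. Let $W_j$ be books with spine $L$ that converge to a $\YY$ set. Suppose that $f_{F_j}(W_j)/\kappa_j\to f$, that $d(E_j,W_j;B(0,1))\le\kappa_j$, and that
\[
D_j(y,s)\le\kappa_js^{1/2}\qquad\text{for }y\in\Sigma(E_j)\cap B(0,1/2),\ s\le1/2 .
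\]
Let $u_1,u_2,u_3$ be the functions given by Lemma \ref{spine}, whose graphs over the pages of $W_j$ describe $E_j$. Then the following holds along a subsequence.
\begin{enumerate}
\item The functions $u_i/\kappa_j$ converge to harmonic functions $v_i$, locally in $C^1$ away from $L$. In $B(0,1/20)$ the $v_i$ are smooth up to $L$, with $C^2$ norm at most $C(1+|f|)$, and
\begin{equation}\label{junction}
\sum_iv_i=0,\qquad\sum_i(\partial_sv_i)\,\nu_i=-f\qquad\text{on }L .
\end{equation}
If $0\in\Sigma(E_j)$ for all $j$, then $v_i(0)=0$.
\item For every Killing field $\xi$ and all balls $B'\Subset B''\subset B(0,1/20)$,
\[
\limsup_j\kappa_j^{-1}d(E_j,e^{\kappa_j\xi}W_j;B')\le C\max_i\sup_{B''}|v_i-\xi\cdot\nu_i| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We drop the index $j$, and write $\eps=\|F-1\|$.

\smallskip\noindent\textbf{Step 1: Estimates near the spine.}
Let $y\in\Sigma\cap B(0,1/2)$. For $\kappa\le s\le1/2$, choose a book $W(y,s)$ that realizes $D(y,s)$ up to an error $\kappa s^{1/2}$. Then $|W(y,s)-W(y,2s)|\le C\kappa s^{-1/2}$ and $|W(y,1/2)-W|\le C\kappa$. Summing over dyadic scales gives $|W(y,s)-W|\le C\kappa s^{-1/2}$. Hence
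\begin{equation}\label{nonconc}
d(E,y+W;B(y,s))\le C\kappa s^{1/2}\qquad\text{for }\kappa\le s\le1/2 .
\end{equation}
By Lemma \ref{spine}, for each $|t|\le1/8$ there is a point $(p(t),t)\in\Sigma$, with $|p(t)|\le C\kappa$. Fix a large constant $M'$. Then \eqref{nonconc} and Theorem \ref{flat} give
\begin{equation}\label{graph}
|u_i(s,t)-p(t)\cdot\nu_i|\le C\kappa s^{1/2},\qquad|\nabla u_i(s,t)|\le C\kappa s^{-1/2}
\qquad\text{for }M'\kappa\le s\le1/8 .
\end{equation}
Theorem \ref{flat} also gives local $C^{1,\beta}$ bounds for $u_i/\kappa$. So a subsequence converges to functions $v_i$ with $|v_i|\le C$ and $|\nabla v_i|\le Cs^{-1/2}$. Since $\sum\nu_i\to0$, \eqref{graph} gives $|\sum v_i|\le Cs^{1/2}$. If $0\in\Sigma$, we can take $p(0)=0$, and then $|v_i(s,0)|\le Cs^{1/2}$.

\smallskip\noindent\textbf{Step 2: The first variation on a sheet.}
Let $w\in L^\perp$ be a fixed vector. Suppose that a field $X$ equals $\phi(s,t)w$ on the $i$-th graph. This graph contributes $\int A_i(\nabla u_i)\cdot\nabla\phi$ to $\delta_FE(X)$, where the function $A_i$ depends only on $F$, $w$ and the page. For the area, $A_i(q)$ is the projection of $w$ on the page, plus $(w\cdot\nu_i)q$, plus $O(|q|^2)$. Therefore, for $F$,
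\begin{equation}\label{expand}
A_i(q)=A_i(0)+(w\cdot\nu_i)\,q+O\big((\eps+|q|)|q|\big),
\end{equation}
and the $s$-component of $A_i(0)$ is $w\cdot S_F(\nu_i)\tau_i$. By \eqref{firstvar}, $\delta_FE(X)=o(\kappa)$. Take first $X$ supported near the interior of one page, divide by $\kappa$, and pass to the limit. We get that each $v_i$ is harmonic.

\smallskip\noindent\textbf{Step 3: The first variation across the spine.}
Let $\phi$ be smooth, supported in $\{s<1/8,\ |t|<1/8\}$, and independent of $s$ for small $s$. Put $m(x)=\max_ix\cdot\tau_i$ and $X=\phi(m(x),t)\,w$. This field is smooth near $E$, and on the $i$-th graph $m(x)=s$.

In the tube $Q=\{m(x)\le M'\kappa\}$, $X$ depends only on $t$. There $\operatorname{div}X=0$, so that
\[
|S_F(\nu):\nabla X|\le C|\pi_LDF(\nu)|\le C(|\pi_L\nu|+\eps),
\]
where $\pi_L$ is the orthogonal projection on $L$ and $C$ depends on $\phi$ and $w$. Cover the relevant part of $Q$ by $C\kappa^{1-n}$ balls of radius $C\kappa$ centered on $\Sigma$. By \eqref{nonconc}, the dilations of $E$ by $1/\kappa$ about any choice of these centers converge to a $\YY$ set with spine $L$. The measures converge, and the convergence is $C^1$ away from the spine. Hence $\int|\pi_L\nu|=o(\kappa^n)$ on each ball, uniformly. Since each ball carries a measure at most $C\kappa^n$, the tube contributes $o(\kappa)$.

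Outside $Q$ we use \eqref{expand}. By \eqref{graph}, the error term contributes at most $C\kappa(\eps+\kappa^{1/2})$. The constant terms contribute exactly $-w\cdot f_F(W)\int\phi(0,t)\,dt$. Divide by $\kappa$ and use dominated convergence. With $V=\sum v_i\nu_i$, we obtain
\[
\int_{s>0}\nabla(w\cdot V)\cdot\nabla\phi=w\cdot f\int\phi(0,t)\,dt .
\]
The admissible functions $\phi$ are $C^1$-dense among the test functions that are even in $s$. So the even extension of $V+sf$ is harmonic. By Step 1, the odd extension of $\sum v_i$ is harmonic too. Since $v_i=\frac13\sum_kv_k+\frac23V\cdot\nu_i$, statement (1) follows.

\smallskip\noindent\textbf{Step 4: Convergence in Hausdorff distance.}
Let $K$ be the supremum in (2), and let $\sigma>0$ be small. At distance at least $\sigma$ from $L$, the estimate follows from the uniform convergence of $u_i/\kappa$.

Now let $z=(0,t)\in L$ be within $\sigma$ of $B'$, and let $y=(p(t),t)$. In $B(z,2\sigma)$, $E$ is $C\kappa\sigma^{1/2}$-close to $y+W$ by \eqref{nonconc}, and $e^{\kappa\xi}W$ is $C_\xi\kappa\sigma$-close to $\kappa\xi(z)+W$. By \eqref{graph} at $s=\sigma$,
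\[
|(p(t)-\kappa\xi(z))\cdot\nu_i|\le\kappa\big(K+C_\xi\sigma^{1/2}+o(1)\big)\qquad\text{for }i=1,2,3 .
\]
The $\nu_i$ span $L^\perp$, so this bounds the distance between the two translates of $W$. Let $j\to\infty$ and then $\sigma\to0$, and Lemma \ref{linear} follows.
\end{proof}

\subsection{Decay of the distance to balanced books}

In this subsection $E$ is as in Theorem \ref{thmC}(1).

\begin{lemma}\label{onestep}
There is a constant $C_0$ such that, for each $\theta\in(0,1/100)$, the following holds when $\eta$ is small enough. For $y\in\Sigma\cap B(0,5/4)$ and $r\le1/4$,
\[
D(y,\theta r)\le C_0\theta^2N(y,r)+C_\theta\,b(r).
\]
\end{lemma}

\begin{proof}
Take counterexamples with $\eta\to0$ and $C_\theta=j$, rescaled so that $y=0$ and $r=1$. Let $\kappa_j=2N_j(0,1)$. Then $\kappa_j\to0$ by Lemma \ref{allscales}. Since $D_j(0,\theta)\le\kappa_j$, we also have $\kappa_j>0$ and $b_j(1)\le\kappa_j/j$. Choose a balanced book $W_j$ with spine through $0$ and $d(E_j,W_j;B(0,1))\le\kappa_j$. After a rotation, Lemma \ref{linear} applies with $f=0$, and $v_i(0)=0$.

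By \eqref{junction}, the linear part of $v_i$ at $0$ is $as+(Bt)\cdot\nu_i$, where the number $a$ and the linear map $B:L\to L^\perp$ do not depend on $i$. This is the normal component of the infinitesimal rotation $\xi(x,t)=(aJx+Bt,-B^{T}x)$. By Lemma \ref{linear}(2),
\[
\limsup_j\kappa_j^{-1}d(E_j,e^{\kappa_j\xi}W_j;B(0,\theta))\le C\theta^2 .
\]
Since $W_j$ is balanced and the area is invariant under rotations, the force of $e^{\kappa_j\xi}W_j$ is at most $C\kappa_j\|F_j-1\|=o(\kappa_j)$. By \eqref{balance}, we can balance this book at a cost $o(\kappa_j)$. This is a contradiction if $C_0$ is large.
\end{proof}

\begin{proposition}\label{decay}
If $\eta$ is small enough, then for $y_0\in\Sigma\cap B(0,1)$ and $0<s\le r\le1/4$,
\begin{align}
N(y_0,r/8)&\le C_1\big(D(y_0,r)+b(r)\big),\label{ND}\\
D(y_0,s)&\le C(s/r)^{1+\beta}\big(D(y_0,r)+b(r)\big).\label{DD}
\end{align}
\end{proposition}

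\begin{proof}
Let $\kappa=D(y_0,r)+b(r)$. For $y\in B(y_0,r)$ write $d_y=r-|y-y_0|$, and set
\[
K=\sup\{(d_y/s)^{1/2}D(y,s):y\in\Sigma\cap B(y_0,r),\ 0<s\le d_y/4\}.
\]
This is finite because $D(y,s)\le s$. Fix $\theta$ with $2C_0\theta^{3/2}\le1/2$, and consider one pair $(y,s)$.

Suppose first that $s\ge\theta d_y/16$. We claim that $D(y,s)\le C\kappa$. If $d_y\le C\kappa$, this is trivial. Otherwise, by Lemma \ref{spine}, $y$ is within $C\kappa$ of the spine of an almost optimal book for $D(y_0,r)$, and we translate that book. So this pair contributes at most $C\theta^{-1/2}\kappa$.

Suppose next that $s<\theta d_y/16$. Every $z\in B(y,s/\theta)$ has $d_z\ge d_y/2$, and hence $N(y,s/\theta)\le K(2s/\theta d_y)^{1/2}$. By Lemma \ref{onestep}, this pair contributes at most $2C_0\theta^{3/2}K+C_\theta\kappa$.

Thus $K\le K/2+C\kappa$, which gives \eqref{ND}.

Now apply Lemma \ref{onestep} to $B(y_0,r/8)$ with a smaller value $\theta'$, chosen so that $C_0C_1\theta'^2\le\frac12(\theta'/8)^{1+\beta}$. With $\lambda=\theta'/8$, we get
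\[
D(y_0,\lambda r)\le\tfrac12\lambda^{1+\beta}D(y_0,r)+Cb(r).
\]
Since $b(\lambda r)=\lambda^{1+\beta}b(r)$, iteration gives \eqref{DD}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
For (1), Lemma \ref{allscales} and \eqref{DD} give $D(y,s)\le\delta's^{1+\beta}$ for $y\in\Sigma\cap B(0,1)$ and $s\le1/4$, where $\delta'\to0$ as $\eta\to0$. We may assume that $b(s)\le\delta's^{1+\beta}$ as well. So the almost optimal books at $y$ converge, as $s\to0$, to a balanced book $W(y)$, and
\[
d(E,W(y);B(y,s))\le C\delta's^{1+\beta},\qquad|W(y)-W(z)|\le C\delta'|y-z|^\beta,\qquad|W(y)-Y|\le C\delta' .
\]
By Lemma \ref{spine}(1), each $z\in\Sigma$ near $y$ lies within $C\delta'|z-y|^{1+\beta}$ of the spine of $W(y)$. Hence the projection of $\Sigma\cap B(0,3/4)$ to the spine of $Y$ is injective. By Lemma \ref{spine}(2), its image covers the ball of radius $2/3$. So $\Sigma$ is a graph there, with $C^{1,\beta}$ norm at most $C\delta'$.

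Let $p\in E\setminus\Sigma$, let $y$ be a nearest point of $\Sigma$, and let $s=|p-y|$. Then $p$ is at distance at least $s/2$ from the spine of $W(y)$. By Theorem \ref{flat}, $E\cap B(p,s/8)$ is a graph over a page of $W(y)$. Its slope is at most $C\delta's^\beta$, and the $C^\beta$ seminorm of its gradient is at most $C\delta'$. By Lemma \ref{spine}(1), these pieces form exactly three sheets around $\Sigma$. The estimates show that the tangent plane to each sheet is $C^\beta$ up to $\Sigma$, with limit at $y$ given by the corresponding page of $W(y)$. This proves (1).

For (2), let $\mathcal S(E)$ be the set of points that are neither regular nor triple. If $E$ is minimal, then $\mathcal S(E)$ is closed and has dimension at most $n-2$. This follows from the usual stratification by tangent cones and from Theorems \ref{flat} and \ref{simon}, because the only minimal cones with $n-1$ directions of invariance are hyperplanes and $\YY$ sets.

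We claim that, if $E$ is almost $F$-minimal in $B(0,2)$ and $\|F-1\|+\Lambda$ is small, then $\mathcal S(E)\cap\overline B(0,1)$ can be covered by finitely many balls, centered in $\overline B(0,1)$, with radii $r_i\le1/2$ and $\sum r_i^\gamma\le1/2$. Indeed, a sequence of counterexamples would converge to a minimal set, which has such a cover by open balls. By Theorem \ref{flat} and (1), the same cover works for the late terms of the sequence. Apply the claim again in each ball of the cover, and iterate. We get $\HH^\gamma(\mathcal S(E)\cap\overline B(0,1))=0$. The general case follows by rescaling.
\end{proof}

\section{The decomposition of $E$ in $\RR^3$}

From now on $n=2$. We call a point of $E$ \emph{tetrahedral} if it is neither regular nor triple; we shall see that this agrees with the introduction. Let $T$ be the $\TT$ set whose edges have the directions
\[
(1,1,1),\quad(1,-1,-1),\quad(-1,1,-1),\quad(-1,-1,1),
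\]
and denote the corresponding unit vectors by $p_1,\dots,p_4$.

We use two elementary facts about the three cones. Suppose that two of them are $\kappa$-close in $B(x,r)$, with $\kappa\le cr$, and that one is a $\TT$ set with vertex in $B(x,r/2)$. Then the other is also a $\TT$ set, and the vertices are within $C\kappa$. If the vertices coincide, the two cones differ by a rotation through an angle at most $C\kappa/r$.

\begin{lemma}\label{Tpoints}
For each small $\delta>0$ there is $\eta>0$ such that the following holds. Let $E$ be almost $F$-minimal in $B(0,1/\eta)$, with $\|F-1\|+\Lambda\le\eta$.
\begin{enumerate}
\item If $x\in B(0,1)$ is tetrahedral, then for each $r\le1$ there is a rotation $R$ such that $d(E,x+RT;B(x,r))\le C\delta r$.
\item If $d(E,T;B(0,1))\le\delta$, then $E$ has a tetrahedral point in $B(0,C\delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorems \ref{compact} and \ref{entire}, if $\eta$ is small, then for each $x\in E\cap B(0,2)$ and $r\le2$ there is a plane, $\YY$ set or $\TT$ set $Z(x,r)$ with $d(E,Z(x,r);B(x,r))\le\delta r$.

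For (1), let $r_k=2^{-k}$. Suppose that $Z(x,r_k)$ has no vertex in $B(x,r_k/10)$. Then it coincides with a plane or a $\YY$ set in $B(x,cr_k)$. If the spine of this set passes close to $x$, apply Theorem \ref{thmC}; otherwise apply Theorem \ref{flat} in a smaller ball. In both cases $x$ is regular or triple, which is excluded. So each $Z(x,r_k)$ is a $\TT$ set with a vertex $z_k\in B(x,r_k/10)$. Comparing consecutive scales, we get $|z_k-z_{k+1}|\le C\delta r_k$. Since $z_k\to x$, it follows that $|z_k-x|\le C\delta r_k$, and we translate the cone.

For (2), start with $z_0=0$. Given $z_k$, choose $x_{k+1}\in E$ within $\delta r_k$ of $z_k$. Then $Z(x_{k+1},r_{k+1})$ is a $\TT$ set, and its vertex $z_{k+1}$ is within $C\delta r_k$ of $z_k$. The $z_k$ converge to a point $x\in E\cap B(0,C\delta)$, around which $E$ is $C\delta r$-close to a $\TT$ set centered at $x$ at every small scale $r$. Such a point cannot be regular or triple.
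\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
After a translation and a dilation, we may assume that $x=0$ and that Lemma \ref{Tpoints} applies, with a constant $\delta'$ as small as we like. The proof of that lemma shows that, if $Z(0,r_k)$ has no vertex in $B(0,r_k/10)$ for some $k$, then $0$ is of type (1) or (2). Otherwise the conclusion of Lemma \ref{Tpoints}(1) holds at $0$.

In this case choose rotations $R_k$ with $d(E,R_kT;B(0,r_k))\le C\delta'r_k$ and $|R_k-R_{k+1}|\le C\delta'$. Interpolate them to a smooth family $R(r)$, constant for $r\ge1$, such that $r|R'(r)|\le C\delta'$. The map $\Theta(z)=R(|z|)z$ is a $(1+C\delta')$-bi-Lipschitz homeomorphism of $\RR^3$.

Apply Theorems \ref{flat} and \ref{thmC} in balls of radius comparable to their distance from $0$. We find that all points of $E\cap B(0,1/2)\setminus\{0\}$ are of type (1) or (2). We also get the following description of $E'=\Theta^{-1}(E)$ in this ball, with a constant $\delta''$ that tends to $0$ with $\delta'$. There are four curves $s\mapsto sp_a+w_a(s)$, with $w_a(0)=0$ and $|w_a'|\le\delta''$. There are six sheets, and each is a graph with slope at most $\delta''$ over the plane of a face of $T$. Its domain is bounded by the projections of two of the curves.

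On each face of $T$, interpolate between the projections of the two displacements $w_a$, linearly in the polar angle. Near $0$, the identity plus this interpolant maps the face onto the domain of the graph. Lift it to the graph. We obtain a map $\Psi$ from a neighborhood of $0$ in $T$ onto a neighborhood of $0$ in $E'$, such that $\Psi-\mathrm{id}$ is $C\delta''$-Lipschitz on each face, and hence on $T$. Extend $\Psi-\mathrm{id}$ to $\RR^3$ by Kirszbraun's theorem. Then $\Phi=\Theta\circ\Psi$ has the required properties.
\end{proof}

\section{The rotation of a tetrahedral point}

In this section $F=1+\eps G$, with $\|G\|\le1$ and $0<\eps\le\eta$. The set $E$ is $F$-minimal in $B(0,1/\eta)$, and $0$ is a tetrahedral point. We denote by $\delta$ a number, tending to $0$ with $\eta$, for which Lemma \ref{Tpoints} holds. We first solve the linear problem on $T$, and then use it to follow the orientation of $E$ from scale to scale.

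\subsection{The torque and the linear problem}

Each face of $T$ has aperture $\ell=\arccos(-1/3)$. Note that $\pi/\ell>3/2$. Near the edge $\RR_+p_a$, the cone $T$ is a $\YY$ set. Its force for the integrand $1+\eps G$ is $\eps f_a$, where $f_a=\sum_iS_G(\nu_i)\tau_i$. Define
\begin{equation}\label{omega}
\omega=\frac1{4\ell}\sum_{a=1}^4p_a\times f_a .
\end{equation}
For a rotation $R$, we denote by $\omega_G(R)$ the vector obtained in this way from $G\circ R$.

\begin{lemma}\label{torque}
For a face of $T$, let $\nu$ be a unit normal and $m$ the unit bisector, and let $\nabla G$ be the gradient of $G$ on the sphere. Then
\[
\omega=\frac{\sin\ell}{4\ell}\sum_{\text{faces}}\Big[\big(\nabla G(\nu)\cdot m\big)\,\nu\times m+\big(\nabla G(\nu)\cdot(\nu\times m)\big)\,m\Big].
\]
\end{lemma}

\begin{proof}
Let $p,q$ be the unit vectors along the edges of a face, ordered so that $p\times q$ is a positive multiple of $\nu$. The inner conormals are $\tau_p=\nu\times p$ and $\tau_q=q\times\nu$. Thus $p\times\tau_p=\nu=-q\times\tau_q$, and
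\[
p\times S_G(\nu)\tau_p+q\times S_G(\nu)\tau_q=(\nabla G\cdot\tau_p)\tau_p-(\nabla G\cdot\tau_q)\tau_q .
\]
Now substitute $\tau_p=\sin(\ell/2)\,m+\cos(\ell/2)\,\nu\times m$ and $\tau_q=\sin(\ell/2)\,m-\cos(\ell/2)\,\nu\times m$.
\end{proof}

We regard a function on the faces of $T$ as a normal vector field, and denote by $z^\perp$ the normal component of a vector $z$.

\begin{lemma}\label{spectral}
Let $v$ be a normal field on $T\cap B(0,1/2)\setminus\{0\}$ that is harmonic on each face and smooth up to the edges. Suppose that it satisfies \eqref{junction} along each edge $\RR_+p_a$, with a constant vector $f_a\perp p_a$. Assume that $|v(x)|\le|x|^{1/2}$ and $|f_a|\le\lambda\le1$, and let $\omega$ be given by \eqref{omega}. Then there is $\Omega\in\RR^3$, with $|\Omega|\le C$, such that
\[
\big|v(x)-\big((\Omega-\omega\log|x|)\times x\big)^\perp\big|\le C\big(|x|^{\pi/\ell}+\lambda|x|\big)\qquad\text{for }|x|\le1/4 .
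\]
\end{lemma}

\begin{proof}
Let $\Gamma=T\cap\mathbb S^2$. On an oriented arc of $\Gamma$, with unit tangent $\tau$ at the point $z$, we use the normal $z\times\tau$. At a vertex we orient the three arcs outwards. The only linear relation between the three normals is $\sum\nu_i=0$. So the homogeneous form of \eqref{junction} says that $\sum\phi_i=0$ and that the three derivatives $\phi_i'$ are equal. With these conditions, $\phi\mapsto-\phi''$ is self-adjoint and nonnegative, with compact resolvent.

Let $\mu^2$ be an eigenvalue with $0<\mu<\pi/\ell$, and let $\phi$ be an eigenfunction. The function $k=\phi'$ does not depend on the orientation of the arcs, and it is continuous on $\Gamma$. It satisfies $-k''=\mu^2k$, and its three outward derivatives at each vertex add up to zero. Since $\sin\mu\ell\neq0$, $k$ is determined by its values at the vertices, and the last condition reads
\[
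\sum_{b\ne a}k(p_b)=3\cos(\mu\ell)\,k(p_a).
\]
The adjacency matrix of the complete graph on four vertices has eigenvalues $3,-1,-1,-1$. Hence $\cos\mu\ell=-1/3$, so that $\mu=1$, and the eigenspace has dimension three. It therefore consists of the fields $\phi_\Xi(z)=(\Xi\times z)^\perp$, $\Xi\in\RR^3$. The quadratic form $\int_\Gamma|\phi_\Xi|^2$ is invariant under the tetrahedral group and has trace $6\ell$. Thus
\begin{equation}\label{gram}
\int_\Gamma\phi_\Xi\cdot\phi_{\Xi'}=2\ell\,\Xi\cdot\Xi' .
\end{equation}

Suppose that $\psi$ satisfies $\sum\psi_i=0$ and $\sum\psi_i'\nu_i=-f_a$ at the vertices. Green's formula gives
\[
\int_\Gamma(\psi''+\psi)\cdot\phi_\Xi=\sum_af_a\cdot(\Xi\times p_a)=4\ell\,\omega\cdot\Xi .
\]
By \eqref{gram} and the Fredholm alternative, there is such a $\psi$ with $\psi''+\psi=2\phi_\omega$ and $|\psi|\le C\lambda$. Then $v_0(rz)=r\psi(z)-r\log r\,\phi_\omega(z)$ is harmonic on the faces and satisfies the same edge conditions as $v$.

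Expand $v-v_0$ in eigenfunctions. The coefficient of an eigenfunction is a combination of $r^{\pm\mu}$, or of $1$ and $\log r$ when $\mu=0$. Since $|v-v_0|\le Cr^{1/2}$, only the powers $r^\mu$ with $\mu=1$ or $\mu\ge\pi/\ell$ remain. Thus $v-v_0=r\phi_\Omega+O(r^{\pi/\ell})$ in $L^2(\Gamma)$. The bound holds uniformly by interior estimates, together with the reflections used in Lemma \ref{linear}.
\end{proof}

\subsection{The equation for the orientation}

For $r\le1$, set
\[
D(r)=\inf_{R\in SO(3)}d(E,RT;B(0,r)),\qquad N(r)=\sup_{s\le r}(r/s)^{1/2}D(s).
\]
By Lemma \ref{Tpoints}, $N(r)\le C\delta r$. We write $\exp(\Omega)$ for the rotation generated by $x\mapsto\Omega\times x$.

\begin{lemma}\label{Tblow}
Consider a sequence $E_j$, $F_j=1+\eps_jG_j$ as above, with $\eta_j\to0$ and $G_j\to G$ in $C^2$. Let $\kappa_j\to0$, with $\eps_j/\kappa_j\to\lambda\in[0,1]$, and suppose that
\[
N_j(1)+d(E_j,T;B(0,1))\le C\kappa_j .
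\]
Then there are a subsequence and a vector $\Omega$, with $|\Omega|\le C$, such that for every $\rho\in(0,1/10)$,
\[
\limsup_j\kappa_j^{-1}d\Big(E_j,\exp\big(\kappa_j(\Omega+\lambda\log(1/\rho)\,\omega_G(I))\big)T;B(0,\rho)\Big)\le C(\rho^{\pi/\ell}+\lambda\rho).
\]
\end{lemma}

\begin{proof}
Sum the differences between the almost optimal rotations over dyadic scales, as for \eqref{nonconc}. This gives
\begin{equation}\label{Tnonconc}
d(E_j,T;B(0,s))\le C\kappa_js^{1/2}\qquad\text{for }s\le1 ;
\end{equation}
for $s\le C\kappa_j^2$ the estimate is trivial.

Let $z\ne0$ be a point on an edge of $T$. Near $z$, the cone $T$ is a $\YY$ set with force $\eps_jf_a(G_j)$. By \eqref{balance}, $E_j$ is $C_z\kappa_j$-close to a balanced book near $z$. For large $j$, we can apply \eqref{ND} in a ball of radius $c|z|$ about $z$. It provides the hypothesis on $D_j(y,s)$ in Lemma \ref{linear}, for a constant multiple of $\kappa_j$. Away from the edges we use Theorem \ref{flat} and Step 2 of the proof of that lemma.

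So, along a subsequence, the functions that describe $E_j$ over $T$, divided by $\kappa_j$, converge to a normal field $v$. This field is harmonic on the faces, and satisfies \eqref{junction} with the forces $\lambda f_a(G)$. By \eqref{Tnonconc}, $|v(x)|\le C|x|^{1/2}$. Apply Lemma \ref{spectral} to $v/C$. Since $|x|\,|\log(|x|/\rho)|\le C\rho$ for $|x|\le2\rho$, we get
\[
\big|v(x)-\big((\Omega+\lambda\log(1/\rho)\,\omega_G(I))\times x\big)^\perp\big|\le C(\rho^{\pi/\ell}+\lambda\rho)\qquad\text{for }|x|\le2\rho .
\]
By Lemma \ref{linear}(2), this gives the desired estimate outside $B(0,\sigma)$, for each $\sigma>0$. In $B(0,\sigma)$ we use \eqref{Tnonconc}, and then let $\sigma\to0$.
\end{proof}

\begin{lemma}\label{Tdecay}
If $\eta$ is small enough, then $N(r)\le C(\delta r^{1/2}+\eps)\,r$ for $r\le1$.
\end{lemma}

\begin{proof}
We claim that, for a small constant $\theta$,
\[
D(\theta s)\le\theta^{3/2}N(s)+C\eps s\qquad\text{for }s\le1 .
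\]
Otherwise take counterexamples with $\eta\to0$ and $C=j$. Rescale them so that $s=1$, and rotate them so that $T$ is almost optimal for $D(1)$. With $\kappa_j=N_j(1)$ we have $\eps_j/\kappa_j\to0$. Lemma \ref{Tblow} gives $\limsup D_j(\theta)/\kappa_j\le C\theta^{\pi/\ell}$, which is less than $\theta^{3/2}$ if $\theta$ is small. This proves the claim.

Multiply by $(r/s)^{1/2}$ and take the supremum over $s\le r$. We get $N(\theta r)\le\theta^{3/2}N(r)+C\eps r$, and the lemma follows by iteration.
\end{proof}

By Lemma \ref{Tdecay}, we can choose rotations $R(r)$, $0<r\le1$, such that
\begin{equation}\label{Rr}
r^{-1}d(E,R(r)T;B(0,r))+|R(r)-R(r')|\le C(\delta r^{1/2}+\eps)\qquad\text{for }r/2\le r'\le r .
\end{equation}
We choose them at the dyadic scales one after the other, using the symmetries of $T$ to stay close to the previous choice. The next proposition says that $R$ approximately solves $R^{-1}\,dR/d\log(1/r)=\eps\,\omega_G(R)$.

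\begin{proposition}\label{ode}
Let $\zeta>0$, and let $K\ge K_0(\zeta)$. If $\eta$ is small enough, depending on $\zeta$ and $K$, then
\begin{align}
|R(r)-R(1)|&\le\zeta&&\text{for }e^{-K}\eps^2\le r\le1,\label{transient}\\
\big|R(e^{-K}r)-R(r)\exp\big(\eps K\omega_G(R(r))\big)\big|&\le\zeta\eps K&&\text{for }r\le\eps^2 .\label{step}
\end{align}
\end{proposition}

\begin{proof}
Summing \eqref{Rr} bounds the left side of \eqref{transient} by $C\delta+C\eps(K+\log(1/\eps))$, which tends to $0$ with $\eta$.

Suppose that \eqref{step} fails along a sequence with $\eta\to0$. Rescale so that $r=1$, and rotate so that $R(r)=I$; this replaces $G$ by $G\circ R(r)$. Since $r\le\eps^2$, Lemma \ref{Tdecay} and \eqref{Rr} allow us to apply Lemma \ref{Tblow} with $\kappa_j=\eps_j$ and $\lambda=1$. Take $\rho=e^{-K}$. In $B(0,\rho)$, the set $E_j$ is $C\eps_j\rho$-close to $\exp(\eps_j(\Omega+K\omega_G(I)))T$. By \eqref{Rr}, it is also $C\eps_j\rho$-close to $R_j(\rho)T$. Both rotations tend to the identity, so they differ by at most $C\eps_j$. Since $|\Omega|\le C$, the left side of \eqref{step} is at most $C\eps_j$ for large $j$, where $C$ does not depend on $K$. This is a contradiction if $\zeta K>C$.
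\end{proof}

\section{Construction of a spiralling minimizer}

\subsection{Choice of the integrand}

Let $e=(1,3,4)/\sqrt{26}$ and $G_0(\nu)=g(\nu\cdot e)$, where $g$ is even. Then $G_0(R\nu)=g(\nu\cdot a)$ with $a=R^{-1}e$. By Lemma \ref{torque}, $\omega_{G_0}(R)$ depends only on $a$, and it equals
\[
\omega(a)=\frac{\sin\ell}{4\ell}\sum_{\text{faces}}g'(\nu\cdot a)\,w(a),\qquad w(a)=(a\cdot m)\,\nu\times m+\big(a\cdot(\nu\times m)\big)\,m .
\]

\begin{lemma}\label{choice}
There are an even polynomial $g$ and a number $\mu>0$ such that $\|G_0\|\le1/2$ and $\omega(e)=\mu e$, and such that the vector field $a\mapsto a\times\omega(a)$ on $\mathbb S^2$ has derivative $-\mu\,\mathrm{Id}$ at its zero $e$.
\end{lemma}

\begin{proof}
The six normals of $T$ are proportional to
\[
(1,-1,0),\quad(1,1,0),\quad(0,1,-1),\quad(0,1,1),\quad(1,0,-1),\quad(1,0,1).
\]
Their products with $(1,3,4)$ are $-2,4,-1,7,-3,5$, and these have distinct nonzero absolute values. By Hermite interpolation, the twelve numbers $g'(\nu\cdot e)$ and $g''(\nu\cdot e)$ can be prescribed freely for an even polynomial $g$.

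The table lists the data for the first four faces, each vector up to a nonzero factor. A bar denotes the image under the map $y\mapsto(y_2-3y_1,\ y_3-4y_1)$, whose kernel is $\RR e$.
\[
\begin{array}{c|c|c|c|c}
m&\nu&w(e)&\overline w&\overline\nu\\\hline
(0,0,1)&(1,-1,0)&(1,1,1)&(2,3)&(1,1)\\
(0,0,1)&(1,1,0)&(2,-2,-1)&(8,9)&(1,2)\\
(1,0,0)&(0,1,-1)&(7,1,1)&(20,27)&(1,-1)\\
(1,0,0)&(0,1,1)&(1,-1,1)&(4,3)&(1,1)
\end{array}
\]
The vectors $w(e)$ span $\RR^3$. So we can choose the values of $g'$ so that $\omega(e)=e$.

The derivative of $a\times\omega(a)$ at $e$ is then an endomorphism of $e^\perp$. It is the sum of a term that depends only on the values of $g'$, and of
\[
y\mapsto\frac{\sin\ell}{4\ell}\sum_{\text{faces}}g''(\nu\cdot e)\,(\nu\cdot y)\ e\times w(e).
\]
This second term is an arbitrary endomorphism, provided that the tensors $\overline w\otimes\overline\nu$ span $\RR^2\otimes\RR^2$. The first and fourth rows span $\RR^2\otimes(1,1)$. Modulo this subspace, the second and third rows give nonzero multiples of $(8,9)$ and $(20,27)$, which are independent. So we can choose the values of $g''$ so that the derivative is $-\mathrm{Id}$. Finally, multiply $g$ by a small $\mu>0$.
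\end{proof}

\subsection{Existence of a minimizer close to $T$}

\begin{lemma}\label{exist}
Let $B$ be a ball centered at $0$ that contains $\overline B(0,1)$, and let $\delta>0$. If $\|F-1\|$ is small enough, there is an $F$-minimal set $E$ in $B$ with $d(E,T;B(0,1))\le\delta$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the class of images of $T\cap B$ under Lipschitz maps into $B$ that are the identity outside a compact subset of $B$. This class is stable under deformations in $B$. A convex integrand in codimension one is elliptic, because the projection on $\nu^\perp$ along $DF(\nu)$ does not increase $\FF$. We may therefore use the direct method of Labourie \cite[Corollary 4.1]{La}: for a class stable under deformations, a minimizing sequence $E_k$ has a subsequence with $\FF|_{E_k}\rightharpoonup\FF|_E$, where $E$ is $F$-minimal in $B$.

Let $F_j\to1$, and let $E^j$ be the sets obtained in this way. We must show that $E^j\to T$. Choose $Z_j\in\mathcal C$, far enough along the $j$-th minimizing sequence, so that $\HH^2|_{Z_j}-\HH^2|_{E^j}\rightharpoonup0$ in $B$ and $\HH^2(Z_j)\le\HH^2(T\cap B)+o(1)$.

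Let $O_1,\dots,O_4$ be the components of $\RR^3\setminus T$. By degree theory, $Z_j\cup(T\setminus B)$ still separates the four sets $O_i\setminus B$. So it contains the interfaces of a partition of $\RR^3$ into four sets of locally finite perimeter, which agrees with $(O_i)$ outside $B$. A subsequence of these partitions converges in $L^1_{\rm loc}$ to a partition $(O_i')$, whose interfaces in $\overline B$ have area at most $\HH^2(T\cap B)$.

We now use the paired calibration of Lawlor and Morgan \cite{LM}. Write $O_i=\{x:x\cdot q_i>x\cdot q_k\text{ for }k\ne i\}$, where $|q_i-q_k|=1$. The calibration shows that the area is at least $\HH^2(T\cap B)$, with equality only if the normal from $O_k'$ into $O_i'$ is $q_i-q_k$ almost everywhere. In that case the indicator function of $O_i'$ is nondecreasing in all the directions of $O_i$. Comparing with its values outside $B$, we get $O_i'\subset O_i$ up to a null set, and so $O_i'=O_i$.

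Lower semicontinuity on open sets, together with the bound on the total area, now gives $\HH^2|_{Z_j}\rightharpoonup\HH^2|_T$ in $B$. The same is then true for $E^j$, and $E^j\to T$ by Theorem \ref{compact}.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

Take $g$ and $\mu$ from Lemma \ref{choice}. We choose, in this order, a small $\rho>0$, a number $\zeta>0$ much smaller than $\mu\rho$, a large $K$, a small $\eta$ for which Proposition \ref{ode} holds, and a small $\eps_0$.

Let $F=1+\eps G$, with $\eps\le\eps_0$ and $\|G-G_0\|\le\zeta$. Then $\|G\|\le1$ and $|\omega_G-\omega_{G_0}|\le C\zeta$. Let $E$ be the set given by Lemma \ref{exist} in $B(0,2/\eta)$. By Lemma \ref{Tpoints}(2), it has a tetrahedral point close to $0$, which we move to the origin. We can choose the rotations in \eqref{Rr} so that $|R(1)-I|\le C\delta\le\zeta$.

\smallskip\noindent\textbf{Step 1: The orientation is trapped.}
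Let $a(r)=R(r)^{-1}e$. We claim that $|a(r)-e|\le\rho$ for all $r\le1$. For $r\ge e^{-K}\eps^2$, this follows from \eqref{transient}. For $r\le\eps^2$ and $a=a(r)$, \eqref{step} gives
\[
a(e^{-K}r)=a+\eps K\,a\times\omega(a)+O(\zeta\eps K).
\]
If $|a-e|\le\rho$ and $\rho$ is small, Lemma \ref{choice} yields
\[
|a(e^{-K}r)-e|\le(1-\eps K\mu/2)\,|a-e|+C\zeta\eps K\le\rho .
\]
The claim follows by induction. Consequently $R(r)\,\omega(a(r))=\mu e+O(\rho)$, and \eqref{step} becomes
\begin{equation}\label{turn}
R(e^{-K}r)=\exp\big(\eps K(\mu e+O(\rho))\big)R(r)\qquad\text{for all }r\le\eps^2 .
\end{equation}

\smallskip\noindent\textbf{Step 2: No blow-up limit is a cone.}
Suppose that $r_k^{-1}E$ converges to a cone $Z$ with vertex $0$, where $r_k\to0$. Then $e^Kr_k^{-1}E$ also converges to $Z$. By \eqref{Rr}, for large $k$ both $R(r_k)T$ and $R(e^{-K}r_k)T$ are $C\eps$-close to $Z$ in $B(0,1/2)$, where $C$ does not depend on $K$. The two rotations are close to each other, so they differ by at most $C\eps$. But by \eqref{turn}, they differ by a rotation through an angle at least $\eps K\mu/2$. This is a contradiction when $K$ is large.

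A blow-up limit cannot be a cone with another vertex either. Indeed, it is $C\eps r$-close to a $\TT$ set centered at $0$ in $B(0,r)$ for every $r>0$. It is therefore not invariant under any line of translations, and at large scales it is close to a $\TT$ set. If it were a cone with vertex $z\neq0$, it would be close to a $\TT$ set centered at $z$ at all scales, and in $B(0,4|z|)$ we would have two nearby $\TT$ sets with vertices $0$ and $z$. This is impossible.

\smallskip\noindent\textbf{Step 3: The triple curves wind.}
By Lemma \ref{spine} and \eqref{Rr}, for $r\le\eps^2$ the four triple curves meet $\partial B(0,r)$ within $C\eps r$ of the points $rR(r)p_i$. We have $R(r)p_i\cdot e=p_i\cdot a(r)=p_i\cdot e+O(\rho)$, and $e$ is not parallel to any $p_i$. So these points stay at a definite angle from the line $\RR e$. By \eqref{turn}, their longitude about this line increases by at least $\eps K\mu/2$ each time $r$ is multiplied by $e^{-K}$. Hence it tends to infinity as $r\to0$. This completes the proof of Theorem \ref{thmB}. \qed

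\begin{remark}\label{stable}
The proof uses only that $E$ is $F$-minimal in $B(0,2/\eta)$ and that $d(E,T;B(0,1))$ is smaller than a constant independent of $\eps$. So, for the integrands of Theorem \ref{thmB}, every such set has a spiralling tetrahedral point.
\end{remark}

\begin{thebibliography}{DDT}

\bibitem[AS]{AS} D. Adams and L. Simon, Rates of asymptotic convergence near isolated singularities of geometric extrema, \emph{Indiana Univ. Math. J.} 37 (1988), 225--254.

\bibitem[All]{All} W. K. Allard, A characterization of the area integrand, \emph{Symposia Mathematica} XIV, Academic Press, 1974, 429--444.

\bibitem[Al]{Al} F. J. Almgren, Existence and regularity almost everywhere of solutions to elliptic variational problems with constraints, \emph{Mem. Amer. Math. Soc.} 4 (1976), no. 165.

\bibitem[CL]{CL} M. Caselli and Z. Lihn, Tetrahedral points and classification of Almgren-minimizing sets in $\RR^3$, arXiv:2610.24362, 2026.

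\bibitem[CES]{CES} M. Colombo, N. Edelen and L. Spolaor, The singular set of minimal surfaces near polyhedral cones, \emph{J. Differential Geom.} 120 (2022), 411--503.

\bibitem[D1]{D1} G. David, H\"older regularity of two-dimensional almost-minimal sets in $\RR^n$, \emph{Ann. Fac. Sci. Toulouse Math.} 18 (2009), 65--246.

\bibitem[D2]{D2} G. David, $C^{1+\alpha}$-regularity for two-dimensional almost-minimal sets in $\RR^n$, \emph{J. Geom. Anal.} 20 (2010), 837--954.

\bibitem[D3]{D3} G. David, Local regularity properties of almost- and quasiminimal sets with a sliding boundary condition, \emph{Ast\'erisque} 411 (2019).

\bibitem[DDT]{DDT} G. David, T. De Pauw and T. Toro, A generalization of Reifenberg's theorem in $\RR^3$, \emph{Geom. Funct. Anal.} 18 (2008), 1168--1235.

\bibitem[DS]{DS} F. Duzaar and K. Steffen, Optimal interior and boundary regularity for almost minimizers to elliptic variational integrals, \emph{J. Reine Angew. Math.} 546 (2002), 73--138.

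\bibitem[FPS]{FPS} V. Franceschi, A. Pratelli and G. Stefani, On the Steiner property for planar minimizing clusters. The anisotropic case, \emph{J. \'Ec. polytech. Math.} 10 (2023).

\bibitem[He]{He} C. Herring, Surface tension as a motivation for sintering, in \emph{The Physics of Powder Metallurgy}, McGraw-Hill, 1951, 143--179.

\bibitem[La]{La} C. Labourie, Weak limits of quasiminimizing sequences, \emph{J. Geom. Anal.} 31 (2021); arXiv:2002.08876.

\bibitem[LM]{LM} G. Lawlor and F. Morgan, Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms, \emph{Pacific J. Math.} 166 (1994), 55--83.

\bibitem[LZ]{LZ} X. Liang and S. Zhang, A generalization of Reifenberg's theorem in $\RR^N$ for flat cones, arXiv:2604.11418, 2026.

\bibitem[Re]{Re} E. R. Reifenberg, Solution of the Plateau problem for $m$-dimensional surfaces of varying topological type, \emph{Acta Math.} 104 (1960), 1--92.

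\bibitem[S1]{S1} L. Simon, Cylindrical tangent cones and the singular set of minimal submanifolds, \emph{J. Differential Geom.} 38 (1993), 585--652.

\bibitem[S2]{S2} L. Simon, Schauder estimates by scaling, \emph{Calc. Var. Partial Differential Equations} 5 (1997), 391--407.

\bibitem[Ta]{Ta} J. E. Taylor, The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces, \emph{Ann. of Math.} 103 (1976), 489--539.

\end{thebibliography}

\end{document}
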